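# Regular models of the Drinfeld and Lubin–Tate towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct equivariant regular models with normal crossings special fiber for all the coverings in the Drinfeld tower and in the Lubin–Tate tower. There is no restriction on the dimension, the level or the residue characteristic.

## 1. Introduction

### 1.1. Statement of the main result

Let $K$ be a finite extension of $\mathbb Q_p$, with integers $O$, uniformizer $\pi$ and residue field $\mathbb F_q$. Fix $n\ge2$. Let $D$ be the central division algebra over $K$ of invariant $1/n$, with maximal order $O_D$ and uniformizer $\Pi$.

Let $\mathcal M$ be Drinfeld's moduli space of rigidified special formal $O_D$-modules of height $n^2$, and let $X$ be the universal module. By [D2], $\mathcal M$ is a disjoint union of copies of the semistable formal model of the $p$-adic symmetric space of dimension $n-1$. The *Drinfeld tower* consists of the finite étale coverings
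$$\Sigma^m=X[\Pi^m]^{\rm rig}\smallsetminus X[\Pi^{m-1}]^{\rm rig}\longrightarrow\mathcal M^{\rm rig},\qquad m\ge1 .$$
They carry an action of $\mathrm{GL}_n(K)\times D^\times$, and they uniformize certain unitary Shimura varieties.

For $m\geq 2$ these coverings are wildly ramified along the whole special fiber. Since $X$ has dimension $n>1$, Drinfeld level structures are not available to extend them. We address the problem of finding regular integral models for them.

**1.1.1.** The special fiber of $\mathcal M$ is a sum of smooth divisors $\Delta_j$, $j\in\mathbb Z/n$, one for each type of vertex in the building. Let $\mathcal Y_m$ be the normalization of $\mathcal M$ in $\Sigma^m$, and set
$$N=q^{m-1}(q^n-1).$$

**Theorem 1.1.2.** *Let $m\geq 1$.*

1. *Form the $N$-th root stack of $\mathcal M$ along the divisors $\Delta_j$. Its normalization in $\Sigma^m$ is regular. On this normalization, the pullbacks of the root divisors are regular and meet transversally.*
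2. *$\mathcal Y_m$ is finite and flat over $\mathcal M$. Every component of its special fiber has multiplicity $N$.*
3. *There is a $\mathrm{GL}_n(K)\times D^\times$-equivariant sequence of normalized blow-ups $\widetilde{\mathcal Y}_m\to\mathcal Y_m$, centered in the special fiber, such that $\widetilde{\mathcal Y}_m$ is regular and its reduced special fiber has strict normal crossings.*

We also treat the Lubin–Tate tower. Let $R_m$ be the deformation ring of a one-dimensional formal $O$-module of height $n$ with Drinfeld level $\pi^m$ structure. This ring is regular [D1], but in general its special fiber does not have normal crossings.

**Theorem 1.1.3.** *There is a $\mathrm{GL}_n(O)\times O_D^\times$-equivariant projective modification of $\operatorname{Spec}R_m$ which is an isomorphism on generic fibers, is regular, and has reduced special fiber with strict normal crossings.*

Let $\Sigma^{m,0}$ be the part of $\Sigma^m$ above one connected component $\mathcal M^0$ of $\mathcal M$.

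**Corollary 1.1.4.** *For every $m$, the following varieties have regular projective models over $\breve O$ whose reduced special fibers have strict normal crossings:*

1. *the quotients $\Gamma\backslash\Sigma^{m,0}$, where $\Gamma$ is a torsion-free cocompact discrete subgroup of $\{g\in \mathrm{GL}_n(K):\det g\in O^\times\}$;*
2. *the Shimura varieties of Harris–Taylor [HT] with Drinfeld level $\pi^m$ and sufficiently small level away from $p$.*

The quotients in (1) are those occurring in the uniformization of unitary Shimura varieties by a single Drinfeld tower, see [RZ, Ch. 6].

### 1.2. Strategy of the proof

After extracting $N$-th roots of the equations of the $\Delta_j$, we rescale the coordinates of $X$ so that all $\Pi^m$-torsion points lie in a closed unit polydisc. This gives a finite flat model of $\Sigma^m$.

Along a stratum of the special fiber, the rescaled group becomes a vector group and $\Pi$ becomes an additive polynomial map. The main point is that the coefficients of this map, in companion form, are local coordinates on the stratum. Regularity then follows from a triangular Jacobian computation.

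It follows that $\mathcal Y_m$ has only quotient singularities by diagonalizable group schemes. One blow-up makes these toroidal. For the Lubin–Tate tower we obtain toroidal charts directly, by ordering the torsion points by divisibility.

### 1.3. Relation to earlier work

The tame covering $\Sigma^1$ is described by Raynaud's theory. See Teitelbaum [T] and Pan [P] for $n=2$, and Wang [Wa] in general. Explicit equations for $X$ in equal characteristic are due to Genestier [G]. Models of both towers obtained by normalization are used in [FGL].

For $n\le3$, regular models of the algebraic quotients exist by the general resolution theorems of Lipman and Cossart–Piltant [CP]. To our knowledge, no regular model of $\Sigma^m$ had been constructed for $n\ge4$ and $m\ge2$.

On the Lubin–Tate side, the case $m=1$ is due to Yoshida [Y]. Weinstein [We] constructed semistable models at all levels for $n=2$ and odd $p$. Our special fibers are not reduced, and semistable reduction in general is not addressed here.

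The recent constructions of regular models in [YZZ] concern parahoric level. Root stacks are used at level of type $\Gamma_1(p)$ by Pappas–Rapoport [PR].

The blow-up in §4 is the torification of Abramovich–de Jong [AdJ], see also [AT]; we prove the case we need. The use of valuations of torsion points in §5 follows Fargues's cell decomposition in [FGL] and parallels work of Fukaya–Kato–Sharifi on Drinfeld modules [FKS].

### 1.4. Organization of the paper

In §2 we compute the leading terms of a special formal module and their variation. Parts (1) and (2) of Theorem 1.1.2 are proved in §3, and part (3) in §4. The Lubin–Tate tower is treated in §5.

**Notations.** $\breve O$ is the completed maximal unramified extension of $O$, and $k$ is its residue field. We write $O_D=O_n[\Pi]$, where $O_n\subset\breve O$ is unramified of degree $n$ over $O$, $\Pi^n=\pi$ and $\Pi a=\sigma(a)\Pi$. The isogeny $\Pi$ of $X$ has degree $q^n$.

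## 2. Leading terms of special formal modules

In this section we attach an additive polynomial map to a special formal module over a stratum, and show that it detects first order deformations.

### 2.1. Weights and degrees

**2.1.1.** A function $f$ on $X$ has *weight* $j\in\mathbb Z/n$ if $f(\zeta y)=\zeta^{q^j}f(y)$ for all $\zeta\in\mu_{q^n-1}\subset O_n$. Since $X$ is special, over a local base it has coordinates $T_j$ of weight $j$. The operator $\Pi^*$ raises weights by one. Hence
$$\Pi^*T_j=x_jT_{j+1}+(\text{nonlinear terms}),\qquad \textstyle\prod_jx_j=\pi .$$
The divisor $\Delta_j$ is given by $x_j=0$.

Fix a closed point of $\mathcal M$, with module $X_0$ over $k$. Its completed local ring $R$ is the universal deformation ring of $X_0$. Let $J\neq\emptyset$ be the set of $j$ for which $x_j$ is not a unit. By Drinfeld's theorem ([D2], [RZ, Ch. 3]), $R$ is regular of dimension $n$, and the $x_b$, $b\in J$, are part of a regular system of parameters. Put $S=R/(x_b)_{b\in J}$.

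**2.1.2.** Take variables $\eta_b$ for $b\in J$, put $\eta_j=1$ for $j\notin J$, and set $\lambda_j=\prod_{i=0}^{n-1}\eta_{j+i}^{\,q^{n-1-i}}$. Then
$$\lambda_j^q=\eta_j^{\,q^n-1}\lambda_{j+1}.\tag{2.1.3}$$
Define $\deg T_j\in\mathbb N^J$ to be the exponent vector of $\lambda_j$. Degrees are compared componentwise.

**Lemma 2.1.4.** *A nonconstant monomial $T^\alpha$ of weight $j$ has degree $\ge\deg T_j$. If $T^\alpha\ne T_j$, its degree is $\ge q\deg T_{j-1}$.*

*Proof.* Replace a factor $T_i^q$ by $T_{i+1}$. This preserves the weight and shortens the monomial. By (2.1.3), it does not increase the degree. After finitely many such steps all exponents are less than $q$. By uniqueness of expansions in base $q$, the monomial is then $T_j$. If any step was made, the previous monomial was $T_{j-1}^q$. ∎

**2.1.5.** For $b\in J$, let $r_b\geq 1$ be minimal with $b-r_b\in J$. The *blocks* $\{b-r_b+1,\dots,b\}$ partition $\mathbb Z/n$. Write $b^+$ for the element of $J$ that follows $b$ cyclically, and write $r=r_b$ when $b$ is clear.

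Within a block, each degree is $q$ times the previous one. Let $d_b$ be the first degree in the block of $b$. By (2.1.3), $q^{r}d_b-d_{b^+}=(q^n-1)e_b$, so the $d_b$ form a basis of $\mathbb Q^J$. In particular, a monomial whose degree is a multiple of $d_b$ involves only variables from that block.

Set
$$T_{b,1}=T_{b-r+1},\qquad T_{b,i+1}=\Pi^*T_{b,i}\quad(1\le i<r).$$
These are again coordinates, because $x_j$ is a unit for $j\notin J$. We call them *companion coordinates*.

### 2.2. The graded group

**2.2.1.** Consider a deformation $X$ of $X_0$ over a complete local $k$-algebra, with $x_b=0$ for all $b\in J$. By Lemma 2.1.4:

- every monomial in the group law $T_j(y+y')$ has degree $\ge\deg T_j$;
- every monomial in $\Pi^*T_j$ has degree $\ge q\deg T_j$.

Keep only the monomials for which equality holds. This gives a polynomial group law $\overline X$ on $\mathbb A^n$, with an endomorphism $\overline\Pi$. By the same lemma, a change of coordinates respecting weights induces a graded isomorphism of pairs $(\overline X,\overline\Pi)$.

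**Proposition 2.2.2.** *In companion coordinates, $\overline X=\mathbb G_a^n$ and*
$$\overline\Pi^*T_{b,i}=T_{b,i+1}\quad(i<r),\qquad \overline\Pi^*T_{b,r}=\sum_{i=1}^{r}a_{b,i}\,T_{b,i}^{\,q^{r-i+1}},$$
*where $a_{b,1}$ is a unit.*

*Proof.* Monomials of degree $d_b$ are linear, so $T_{b,1}$ is additive on $\overline X$. Its images under powers of $\overline\Pi^*$ are then additive too. Thus $\overline X=\mathbb G_a^n$, and $\overline\Pi^*T_{b,r}$ is an additive polynomial of degree $q^rd_b$. This gives the displayed form.

The scheme $X_0[\Pi]$ has length $q^n$. Its ring is the quotient of $k[[T_{b,1}:b\in J]]$ by the series $f_b$ obtained from $\Pi^*T_{b,r}$ by setting all other variables to zero.

Let $w_b>0$ be the sum of the entries of $d_b$, and substitute $T_{b,1}=s_b^{w_b}$. The length becomes $q^n\prod w_b$. The order of $f_b$ in the variables $s$ is at least $q^{r_b}w_b$, and it is strictly larger if $a_{b,1}$ vanishes in $k$. The length of a zero-dimensional complete intersection is at least the product of the orders of its equations. Since $\sum r_b=n$, no $a_{b,1}$ can vanish. ∎

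**2.2.3.** Another choice of $T_{b,1}$ multiplies its leading term by a unit $c$. This multiplies $a_{b,i}$ by $c^{1-q^{r-i+1}}$. Since $R$ is strictly henselian, we can fix companion coordinates over $R$ for which $a_{b,1}=1$ in $S$. We do so from now on.

### 2.3. Variation of the coefficients

**2.3.1.** We use Cartier theory for formal $O$-modules ([D2, §1], [BC, II.1], [Z]). Over an $O$-algebra $B$, these are equivalent to reduced modules over a ring $E$ topologically generated by $W_O(B)$, $F$ and $V$. Any relations
$$F\gamma_j=\sum_{h,i}V^h\alpha_{h,i,j}\gamma_i,\qquad\alpha_{h,i,j}\in W_O(B),$$
define a reduced module with $V$-basis $(\gamma_j)$. Elements of the module are curves in the formal group, and $(V^h[c]\gamma)(t)=\gamma(ct^{q^h})$.

A special formal $O_D$-module over a local $\breve O$-algebra has a homogeneous $V$-basis $(\gamma_j)_{j\in\mathbb Z/n}$, with
$$\Pi\gamma_j=\sum_{h\ge0}V^h[c_{j,h}]\gamma_{j-1+h}.\tag{2.3.2}$$
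Writing a point as $\sum_j\gamma_j(T_j)$ gives coordinates $T_j$ of weight $j$. We call them *Cartier coordinates*. The following converse is standard, cf. [BC, II.2] for $n=2$.

**Lemma 2.3.3.** *Any constants $c_{j,h}\in B$ with $\prod_jc_{j,0}=\pi$ arise from a special formal $O_D$-module, compatibly with base change.*

*Proof.* Define an $E$-linear operator $\Pi$ on $\bigoplus E\gamma_j$ by (2.3.2). Then $\Pi^n\gamma_j=[\pi]\gamma_j+V\beta_j$, where $\beta_j\in\sum_iW_O(B)[[V]]\gamma_i$. We have $\pi-[\pi]=VeF$ for a unit $e\in W_O(O)$.

Put $\rho_j=eF\gamma_j-\beta_j$, so that $V\rho_j=(\pi-\Pi^n)\gamma_j$. The quotient $M$ by the $\rho_j$ is reduced, with $V$-basis $(\gamma_j)$. The element $V\Pi\rho_j=(\pi-\Pi^n)\Pi\gamma_j$ vanishes in $M$. Since $V$ is injective on $M$, so does $\Pi\rho_j$. Hence $\Pi$ descends to $M$, and $\Pi^n=\pi$ there.

Give $\gamma_j$, $V$, $F$ the weights $j$, $-1$, $1$. The relations are homogeneous. Letting $O_n$ act through $\sigma^j$ in weight $j$ completes the $O_D$-action. ∎

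**Proposition 2.3.4.** *The differentials $da_{b,i}$, for $b\in J$ and $2\le i\le r_b$, form a basis of the cotangent space of $S$.*

*Proof.* Their number is $n-|J|=\dim S$. It suffices to show that they take arbitrary prescribed values $\alpha_{b,i}\in k$ on some tangent vector.

We first compute $(\overline X,\overline\Pi)$ in Cartier coordinates, for any $X$ as in 2.2.1. By homogeneity, each companion coordinate of the leading term $\overline\gamma_j(t)$ has the form $ct^{q^h}$. So $\overline\gamma_j$ is a homomorphism, and $\overline X=\mathbb G_a^n$ in Cartier coordinates as well. Taking leading terms in (2.3.2) gives
$$\overline\Pi\,\overline\gamma_j(t)=\sum_h\overline\gamma_{j-1+h}\big(c_{j,h}t^{q^h}\big).$$
Here $h$ runs over the indices with $q^h\deg T_j=q\deg T_{j-1+h}$. By 2.1.5, every additive endomorphism that multiplies degrees by $q$ has this form.

Now let $\Psi$ be the endomorphism of $\overline X_0\otimes k[\epsilon]$ obtained by adding $\epsilon\alpha_{b,i}$ to the companion coefficients of $\overline X_0$. Write $\Psi$ in the Cartier coordinates of $X_0$. This deforms the constants $c_{j,h}$ appearing in the last display. Leave the other constants unchanged. In particular, $c_{b+1,0}$ remains zero for $b\in J$.

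Lemma 2.3.3 gives a deformation of $X_0$ over $k[\epsilon]$ whose graded pair is $(\overline X_0\otimes k[\epsilon],\Psi)$. It is classified by a map $S\to k[\epsilon]$.

The leading term of the pulled back coordinate $T_{b,1}$ differs from the constant one by a factor $c\in1+k\epsilon$. Both coordinates have $a_{b,1}=1$, so $c^{q^r-1}=1$ and $c=1$. Hence $da_{b,i}$ takes the value $\alpha_{b,i}$. ∎

## 3. Regularity over the root stack

In this section we construct the normalization in Theorem 1.1.2 (1) explicitly over completed local rings.

### 3.1. Set-up

**3.1.1.** Let $Z$ be one of the following schemes:

- $\operatorname{Spec}A$, for an affine open $\operatorname{Spf}A\subset\mathcal M$;
- the projective $\breve O$-scheme algebraizing $\Gamma\backslash\mathcal M^0$, which exists by [M].

In both cases $Z$ is excellent, and its closed points lie in the special fiber. The finite group schemes $X[\Pi^m]$ algebraize, so we get a finite étale covering $\Sigma\to Z[1/\pi]$. Let $Y$ be the normalization of $Z$ in $\Sigma$.

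The root stack is $[Z^\sharp/\mathbb G_m^n]$, where locally
$$\mathcal O_{Z^\sharp}=\mathcal O_Z[u_j^{\pm1},\eta_j]_{j\in\mathbb Z/n}\big/(x_j-u_j\eta_j^N).$$
The torus gives $\eta_j$ degree $e_j$ and $u_j$ degree $-Ne_j$. The normalization of $Z^\sharp$ in $\Sigma\times\mathbb G_m^n$ is $Y^\sharp=\operatorname{Spec}_Y\bigoplus_{a\in\mathbb Z^n}\mathcal A_a$, where
$$\mathcal A_a=\Big\{f\in\mathcal O_Y[1/\pi]\ :\ \operatorname{div}f+\tfrac1N\textstyle\sum_ja_j\Delta_j\ge0\text{ on }Y\Big\}.$$

**Theorem 3.1.2.** *The scheme $Y^\sharp$ is regular. At each of its points, the $\eta_j$ which vanish there are part of a regular system of parameters.*

The locus where this fails is closed and stable under the torus, so its image in $Z$ is closed. We may therefore work above a closed point of $Z$, with the notation of §2. The fiber of $Z^\sharp$ there is a single orbit. At one of its points, the completed local ring is a power series ring over
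$$R'=R[[u_b-1,\eta_b]]_{b\in J}\big/(x_b-u_b\eta_b^N).$$
This ring is regular, and $R'/(\eta_b)_{b\in J}=S[[u_b-1]]$. Normalization commutes with regular base change, so it suffices to study the normalization of $R'$ in $\Sigma$.

### 3.2. A finite flat model

**3.2.1.** For $0\le l\le m$, let $\mathbb B_l$ be the formal affine $n$-space over $R'$, with coordinates $U_j$ defined by
$$T_j=\lambda_j^{q^{m-l}}U_j.$$
Here the $T_j$ are the companion coordinates fixed in 2.2.3.

We claim that $\Pi$ induces morphisms $\Pi_l:\mathbb B_l\to\mathbb B_{l-1}$ for $l\ge1$. The nonlinear terms are integral after rescaling, by Lemma 2.1.4. They tend to zero because each $\lambda_j$ lies in the maximal ideal. The linear coefficient is $1$ for $j\notin J$. For $b\in J$, (2.1.3) shows that it is
$$x_b\,(\lambda_{b+1}/\lambda_b^q)^{q^{m-l}}=u_b\,\eta_b^{(q^n-1)(q^{m-1}-q^{m-l})}.$$
This proves the claim.

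Modulo the $\eta_b$, we therefore have $\Pi_l=\overline\Pi$ for $l\ge2$. For $l=1$, the coordinate $(b,r_b)$ has the additional term $u_bU_{b^+,1}$.

By Proposition 2.2.2, each $\Pi_l$ is finite free of degree $\prod q^{r_b}=q^n$ on the closed fiber. By completeness and flatness over $R'$, the same holds for $\Pi_l$ itself.

**3.2.2.** The closed fiber of $\Pi_1^{-1}(0)$ is given by
$$U_{b,i}=0\quad(i\geq 2),\qquad U_{b,1}^{q^{r_b}}+U_{b^+,1}=0 .$$
It is étale, and at each nonzero point all the $U_{b,1}$ are nonzero. So $\Pi_1^{-1}(0)$ consists of $q^n$ disjoint sections.

Let $W\subset\mathbb B_m$ be the inverse image of the nonzero sections under $\Pi_2\circ\cdots\circ\Pi_m$. We regard $W$ as a finite flat $R'$-scheme. Its degree is $(q^n-1)q^{n(m-1)}$.

The map $T_j=\lambda_jU_j$ sends $W$ to $X[\Pi^m]$. After inverting $\pi$ it is a closed immersion, and its image avoids $X[\Pi^{m-1}]$. Comparing degrees gives
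$$W[1/\pi]=\Sigma\times_Z\operatorname{Spec}R'.$$

### 3.3. Proof of Theorem 3.1.2

**3.3.1.** A point of $W$ is a sequence of points $y_l\in\mathbb B_l$ with $\Pi_ly_l=y_{l-1}$ and $y_0=0$. Put $t_{b,l}=U_{b,1}(y_l)$, and $t_{b,l}=0$ for $l\le0$. The $t_{b,1}$ are units. By the definition of companion coordinates, $U_{b,i}(y_l)=t_{b,l-i+1}$.

Let $W_0\subset W$ be the locus where all $\eta_b$ vanish. Over $S[[u_b-1]]$, it is cut out in the variables $t_{b,l}$ by the equations
$$\sum_{i=1}^{r}a_{b,i}\,t_{b,l-i+1}^{\,q^{r-i+1}}+\delta_{l,1}\,u_bt_{b^+,1}-t_{b,l-r}=0\qquad(b\in J,\ 1\le l\le m).$$
We are in characteristic $p$, and $a_{b,1}=1$. So at a closed point the differentials of these equations are
$$\begin{aligned}
&t_{b^+,1}\,du_b+u_b\,dt_{b^+,1}, && l=1,\\
&t_{b,1}^{\,q^{r-l+1}}da_{b,l}+\textstyle\sum_{2\le i<l}(*)\,da_{b,i}, && 2\le l\le r,\\
&-dt_{b,l-r}+\textstyle\sum_{2\le i\le r}(*)\,da_{b,i}, && l>r .
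\end{aligned}$$

By Proposition 2.3.4, the $da_{b,i}$ with $i\ge2$, the $du_b$ and the $dt_{b,l}$ form a basis of the ambient cotangent space. The displayed differentials are therefore linearly independent, and $W_0$ is regular.

Since $W$ is flat over $R'$, the $\eta_b$ form a regular sequence on it. Thus $W$ is regular, and the $\eta_b$ are part of a regular system of parameters. In particular, $W$ is the required normalization. This proves Theorem 3.1.2, and hence Theorem 1.1.2 (1). ∎

**3.3.2.** *Proof of Theorem 1.1.2 (2).* The maps $Y^\sharp\to Z^\sharp\to Z$ are flat, and $\mathcal O_Y=\mathcal A_0$ is a direct summand of $\bigoplus\mathcal A_a$. So $Y$ is flat over $Z$.

To compute multiplicities we may take $J=\{b\}$. The components of the special fiber of $W$ have multiplicity $N$, so the multiplicities on $Y$ divide $N$.

The computation above shows that $dt_{b,m}\ne0$ at every closed point of $W_0$. Hence $T_{b,1}=\eta_bt_{b,m}$ has order one along each component of $W_0$. This function is a coordinate of the torsion point, so it comes from $Y\times_Z\operatorname{Spec}R$. The multiplicities are therefore equal to $N$. ∎

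## 4. Resolution of the quotient singularities

In this section we pass from the regular stack to a regular scheme.

### 4.1. Log regular schemes

Call a flat $\breve O$-scheme *toroidal* if it is log regular in the Zariski topology, with boundary its special fiber. We use the following facts.

(a) Log regularity can be checked at closed points. A log regular scheme is normal, and its log structure is determined by its boundary [K].

(b) Let $P$ be a chart of a log regular scheme, and let $P\subset Q\subset P^{\rm gp}$ with $Q$ finitely generated and saturated. Base change along $\mathbb Z[P]\to\mathbb Z[Q]$ gives a birational log regular scheme. The normalized blow-up of a monomial ideal is covered by such base changes ([K], [N, §4]).

(c) An excellent log regular scheme has a canonical sequence of saturated log blow-ups which makes it regular. This sequence is an isomorphism away from the boundary and commutes with strict regular morphisms [IT, §3.4].

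For a toroidal scheme, (c) produces a regular scheme whose reduced special fiber has strict normal crossings.

### 4.2. A toroidal modification

Let $Y'$ be the normalized blow-up of $Y$ along the product of the ideals $\mathcal A_{-a}$, for $a\in\{0,\dots,N-1\}^n$. This product is the unit ideal on the generic fiber.

**Proposition 4.2.1.** *The scheme $Y'$ is toroidal.*

*Proof.* Let $y\in Y$ be a closed point. Put $B_0=\mathcal O_{Y,y}$ and $\mathcal A=\bigoplus\mathcal A_{a,y}$. The degrees of the homogeneous units of $\mathcal A$ form a lattice $L\supset N\mathbb Z^n$. Choose such units $w_1,\dots,w_n$ whose degrees are a basis of $L$.

The homogeneous non-units generate a prime ideal of height $n$, with quotient $k[w_i^{\pm1}]$. By Theorem 3.1.2 and the graded Nakayama lemma, this ideal has homogeneous generators $v_1,\dots,v_n$ which include the $\eta_b$, $b\in J$.

Thus $B=\mathcal A/(w_i-1)$ is a regular local ring with parameters $v_i$. It is graded by $\mathbb Z^n/L$ and finite over its degree zero part $B_0$. By Nakayama's lemma, each graded piece $B_a$ is generated over $B_0$ by the monomials $v^\alpha$ of degree $a$. The monomials of degree zero therefore define a log regular structure on $B_0$. The ideals $\mathcal A_{-a}$ are monomial for it, and as modules they run through all the $B_a$.

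This log structure may have horizontal boundary components $v_i=0$. We show that they can be removed on $Y'$.

Let $y'\in Y'$ lie above $y$. For each $a$, choose a monomial $g_a\in B_a$ which generates $B_a$ at $y'$. By (b), a log regular chart at $y'$ is the saturation $Q$ of the monoid generated by the elements $v^\alpha/g_{\deg v^\alpha}$.

Let $I$ be the set of $i$ for which the divisor $v_i=0$ is horizontal and its strict transform contains $y'$. Every $B_a$ contains a monomial in the $\eta_b$. Hence no $g_a$ involves a variable $v_i$ with $i\in I$.

Put $h_i=v_i/g_{\deg v_i}$ for $i\in I$. Replacing $v_i$ by $g_{\deg v_i}$ in a monomial does not change its degree. So each generator $v^\alpha/g_{\deg v^\alpha}$ is a monomial in the $h_i$ times a generator involving no $v_i$ with $i\in I$. Therefore
$$Q=\mathbb N^I\oplus Q',$$
where $\mathbb N^I$ is generated by the $h_i$, and $Q'$ consists of the elements involving none of these $v_i$.

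Let $C$ and $C'$ be the quotients of $\mathcal O_{Y',y'}$ by the non-units in $Q$ and in $Q'$ respectively. Then $C=C'/(h_i)_{i\in I}$ is regular. Kato's dimension inequality [K, 2.3] gives $\dim C'\ge\dim C+|I|$. Hence $C'$ is regular of exactly that dimension, and $Q'$ is also a log regular chart.

The boundary of $Q'$ has no horizontal component through $y'$. It contains the special fiber, because $\pi$ is a unit times $\prod\eta_b^N\in Q'$. ∎

**4.2.2.** Applying (c) to $Y'$, with $Z$ projective, proves Corollary 1.1.4 (1).

All the constructions commute with the regular ring maps that come from inclusions of affine opens of $\mathcal M$. They therefore glue after $\pi$-adic completion. They are also invariant under automorphisms which permute the $\Delta_j$. This proves Theorem 1.1.2 (3). ∎

## 5. The Lubin–Tate tower

In this section we prove Theorem 1.1.3 and the remaining part of Corollary 1.1.4.

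### 5.1. Ordering the torsion points

**5.1.1.** Put $\Lambda=(\pi^{-m}O/O)^n$, and let $\varphi:\Lambda\to\mathfrak m_{R_m}$ be the universal level structure. By [D1, §4], $\varphi$ takes every basis of $\Lambda$ to a regular system of parameters. By the definition of a level structure, we have up to units
$$\varphi(\pi v)=\prod_{w\in\Lambda[\pi]}\varphi(v+w),\qquad\pi=\prod_{0\ne w\in\Lambda[\pi]}\varphi(w).\tag{5.1.2}$$
In particular, $\varphi(v)$ divides $\pi$ for all $v\ne0$.

Let $Y'$ now denote the normalized blow-up of $R_m$ along the product of the ideals $(\varphi(v),\varphi(v'))$, for $v,v'\ne0$.

**Proposition 5.1.3.** *The scheme $Y'$ is toroidal.*

*Proof.* Let $C$ be its local ring at a closed point. Write $\nu(v)$ additively for the class of $\varphi(v)$ modulo $C^\times$, with $\nu(0)=\infty$. These classes are totally ordered by divisibility. We have $\nu(v+v')\ge\min(\nu(v),\nu(v'))$, and $\nu$ is invariant under $O^\times$.

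Put $\psi(s)=\sum_{w\in\Lambda[\pi]}\min(s,\nu(w))$, a strictly increasing function. By (5.1.2), $\nu(\pi v)\ge\psi(\nu(v))$. Equality holds if $v$ maximizes $\nu$ on the coset $v+\Lambda[\pi]$.

*An adapted basis.* Choose a basis $g_{1,1},\dots,g_{1,n}$ of $\Lambda[\pi]$ which splits the filtration given by $\nu$. For $l<m$, let $g_{l+1,i}$ be a preimage of $g_{l,i}$ under $\pi$ with $\nu$ maximal. Call the $g_{l,i}$ the generators. Each $v\in\Lambda$ has a unique expansion in the generators with Teichmüller coefficients.

We claim that $\nu(v)$ is the least value of $\nu$ on the generators occurring in $v$. We may assume that these all have the same value $s$. Induct on the largest $l$ that occurs. The case $l=1$ holds by construction. Otherwise induction gives $\psi(s)=\nu(\pi v)\ge\psi(\nu(v))$, so $\nu(v)=s$.

For $v\neq 0$, choose a generator $g(v)$ occurring in $v$ with $\nu(g(v))=\nu(v)$.

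*A monomial chart.* The elements $z_i=\varphi(g_{m,i})$ are regular parameters of $R_m$. Define monomials in them by
$$\mu(g_{m,i})=z_i,\qquad\mu(g_{l,i})=\prod_{w\in\Lambda[\pi]}\mu\big(g(g_{l+1,i}+w)\big)\quad(l<m).$$
This recursion is well founded, since the generators on the right have value at most $\nu(g_{l+1,i})<\nu(g_{l,i})$. By (5.1.2), $\varphi(v)/\mu(g(v))$ is a unit of $C$.

Let $P$ be the saturated monoid of Laurent monomials generated by the $z_i$ and the ratios $\mu(g)/\mu(g')$ with $\nu(g)\ge\nu(g')$. By §4.1 (b), $R_m[P]$ is log regular. It is contained in $C$. Let $C'$ be its localization dominated by $C$.

*Comparison of $C'$ and $C$.* We claim that $\varphi(g)\in\mu(g')C'$ whenever $g,g'$ are generators with $\nu(g)\ge\nu(g')$. Use induction on $\nu(g')$ and, for fixed $g'$, descending induction on the index $l$ of $g=g_{l,i}$.

For $l=m$ the claim holds by the definition of $P$. Otherwise put $g^+=g_{l+1,i}$. There are two cases.

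- If $\nu(g^+)\ge\nu(g')$, use that $\varphi(g^+)$ divides $\varphi(g)$.
- If $\nu(g^+)<\nu(g')$, the first induction shows that $\mu(g(g^++w))$ divides $\varphi$ of every generator occurring in $g^++w$. Hence it divides $\varphi(g^++w)$. By (5.1.2), $\varphi(g)\in\mu(g)C'\subset\mu(g')C'$.

The claim implies that $\varphi(v)/\mu(g(v))$ lies in $C'$. It is a unit there, because it is a unit in $C$. So all the ideals $(\varphi(v),\varphi(v'))$ are principal in the normal ring $C'$. The universal property of the normalized blow-up gives $C'=C$.

Finally, each $z_i$ divides $\pi$, and $\pi$ is a unit times a monomial. So the boundary of the chart $P$ is the special fiber. ∎

### 5.2. Conclusion

The ideal that we blew up is invariant under $\mathrm{GL}_n(O)\times O_D^\times$. Theorem 1.1.3 therefore follows from Proposition 5.1.3 and §4.1 (c).

On a Harris–Taylor model with Drinfeld level structure $\varphi$, let $I_v$ be the ideal of the locus where the section $\varphi(v)$ vanishes. The completed local rings at closed points are power series rings over the rings $R_m$ for heights $h\le n$ [HT, III.4]. In such a ring, $I_v$ is generated by the coordinate of $\varphi(v)$ if this section lies in the connected part, and is the unit ideal otherwise.

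Proposition 5.1.3 applies in every height, so the normalized blow-up of $\prod_{v,v'\neq0}(I_v+I_{v'})$ is toroidal. Applying §4.1 (c) proves Corollary 1.1.4 (2). ∎
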